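\documentclass{amsart}
\usepackage{amssymb,amsmath}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\NN}{\mathbb N}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\TT}{\mathbb T}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\allowdisplaybreaks

\begin{document}

\title[Cantor spectrum for magnetic Schr\"odinger operators]{Cantor spectrum for a
two-dimensional magnetic Schr\"odinger operator: The case of an arbitrary
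irrational flux}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider periodic magnetic Schr\"odinger operators in the plane, with
irrational flux. For an explicit class, which contains the Landau Hamiltonian
with a cosine potential and purely magnetic operators with wells, the spectrum
is shown to be a Cantor set near the groundstate energy. This holds for every
irrational flux and every strength of the modulation, and it survives all small
periodic perturbations of the coefficients. In the semiclassical limit we obtain
Cantor spectrum in whole Landau bands for an open class of analytic fields. For
the cosine potential of any strength, we obtain it in a set of Landau bands of
density one. The three results follow from one criterion in the irrational
rotation algebra.
\end{abstract}

\subjclass[2020]{35P20, 35J10, 47B80, 81Q10}
\keywords{magnetic Schr\"odinger operator, magnetic wells, semiclassical limit,
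spectral gaps, Cantor spectrum, Ten Martini Problem}
\maketitle

\section{Preliminaries and main results}

Let $g$ be a Riemannian metric on $\RR^2$, ${\bf B}=b\,dx_g$ a magnetic field
with $b>0$, and $V$ a real potential. All three are smooth and
$\ZZ^2$-periodic. Given $\bf A$ with $d{\bf A}={\bf B}$ and $h>0$, consider the
self-adjoint operator
\[
H^h=(ih\,d+{\bf A})^*(ih\,d+{\bf A})+V
\]
in $L^2(\RR^2,dx_g)$, and put $\lambda_0(H^h)=\inf\Sp(H^h)$. By Moser's lemma we
may choose periodic coordinates in which ${\bf B}=B\,dx_1\wedge dx_2$ with a
constant $B$. Set
\[
w=\sqrt{\det g}=B/b\,,\qquad G=w\,g^{-1}\,,\qquad \nabla^h_j=ih\,\partial_{x_j}+A_j\,.
\]
Then $\det G=1$ and
\begin{equation}\label{e:P}
H^h-z=w^{-1}P(z)\,,\qquad P(z)=\sum_{i,j}\nabla^h_iG^{ij}\nabla^h_j+w(V-z)\,.
\end{equation}
The number of flux quanta per cell is $B/2\pi h$. We say that \emph{the flux is
irrational} if this number is irrational.

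Our subject is the gaps of $\Sp(H^h)$. Helffer and Kordyukov \cite{HK08,HK11}
proved that, in the presence of magnetic wells, there are at least $N$ gaps when
$h\le h_N$. Since the work of Azbel \cite{Az} and Hofstadter \cite{Hof}, much
more is expected: for irrational flux the spectrum should be a Cantor set (see
\cite{Gr}). Some hypothesis is needed, because data depending on one variable
give intervals.

For Harper's lattice model this is the Ten Martini Problem, solved by Avila and
Jitomirskaya \cite{AJ} after the work of Puig \cite{Pu}. Ge, Jitomirskaya and You
\cite{GJY1,GJY2,GJY3} extended it to large classes of discrete Schr\"odinger
operators with analytic potentials (see also \cite{LXZ}). Quantum graphs that
reduce exactly to Harper's model are treated in \cite{BGP}. For $H^h$ itself,
Helffer and Sj\"ostrand \cite{HS1,HS2} obtained Cantor spectrum in certain
asymptotic regimes. They need a fourfold symmetry and a flux all of whose partial
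quotients are large, which is a set of fluxes of measure zero. One obstacle to
going further is that effective Hamiltonians for $H^h$ have infinite range in
both lattice directions.

We say that a closed subset of $\RR$ is \emph{of Cantor type} in an open set $I$
if it has neither interior points nor isolated points in $I$. We say that a real
periodic function $f$ is \emph{of positive type} if, for $j=1,2$ and every value
of the other variable,
\[
\int_0^1f(x)e^{-2\pi inx_j}\,dx_j\ \ \text{is $\ge0$ for $n\ge2$ and is $>0$ for $n=1$.}
\]
Examples are $c+v_1\cos2\pi x_1+v_2\cos2\pi x_2$ with $v_1,v_2>0$, and lattice
sums of Gaussians $e^{-t_1x_1^2-t_2x_2^2}$. For the first theorem we assume that:
\begin{itemize}
\item $G$ is constant and diagonal, that is, $g$ is conformal to the flat metric
of a rectangular lattice;
\item either $V=0$ and $1/b$ is of positive type, or $b$ is constant and $-V$ is
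of positive type.
\end{itemize}

\begin{thm}\label{t:bottom}
Under these assumptions, for every $h>0$ with irrational flux there is
$\varepsilon>0$ such that $\Sp(H^h)$ is of Cantor type in
$]-\infty,\lambda_0(H^h)+\varepsilon[$. The same holds after any smooth periodic
perturbation of $g$, $\bf A$ and $V$ which is small enough in $C^0$.
\end{thm}

There is no small parameter here. In particular the theorem applies to the Landau
Hamiltonian with the potential $v_1\cos2\pi x_1+v_2\cos2\pi x_2$, for all
$v_1,v_2\neq0$ (a translation adjusts the signs) and all irrational fluxes.

In the semiclassical limit the energy window can be made macroscopic. Now assume
that:
\begin{itemize}
\item $V=0$;
\item $w$ and $G$ extend as bounded holomorphic functions to a tube
$\{|\im x|<\rho\}$ in $\CC^2$, on which $\re G\ge c>0$.
\end{itemize}
For $\mu\in\RR$ take $k_0$ with $2k_0+1>|\mu|\sup|w|/B$, the supremum being over
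the tube, and put
\[
F_\mu(x)=\prod_{k=0}^{k_0}\Big(2k+1-\frac{\mu\,w(x)}B\Big)\,.
\]
Its zeros form the complex level curves $(2k+1)b=\mu$. We call $\mu$
\emph{simple} if there are continuous $1$-periodic functions $\rho_1,\rho_2$ with
values in $]0,\rho[$ such that
\[
F_\mu(x_1-i\rho_1(x_2),x_2)\quad\text{and}\quad F_\mu(x_1,x_2-i\rho_2(x_1))
\]
have no zeros on $\RR^2/\ZZ^2$ and have winding numbers $(1,0)$ and $(0,1)$
respectively. Thus each coordinate line meets the level curves exactly twice per
period in a suitable complex strip. This is an open condition on $\mu$, $w$ and
$G$.

\begin{thm}\label{t:semi}
Let $K$ be a compact set of simple numbers. There exists $h_0>0$ such that, for
every $h\in\,]0,h_0]$ with irrational flux, $\Sp(H^h)$ is of Cantor type in a
neighborhood of $hK$.
\end{thm}

\begin{cor}\label{c:semi}
Let $V=0$. In each of the following cases, the conclusion holds for all
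sufficiently small $h$ with irrational flux.
\begin{enumerate}
\item Let $G$ be constant and diagonal, let $1/b$ be entire and of positive type,
and put $b_0=\min b$. Then $\Sp(H^h)$ is of Cantor type in
$]-\infty,h(b_0+\varepsilon)[$, with $\varepsilon>0$ independent of $h$.
\item On the Euclidean plane, let
$b=B+\epsilon(v_1\cos2\pi x_1+v_2\cos2\pi x_2)$ with $v_1,v_2\ne0$. For any
$C>0$, if $\epsilon>0$ is small enough, $\Sp(H^h)$ is of Cantor type in
$]-\infty,Ch[$.
\end{enumerate}
\end{cor}

The last theorem concerns high energies, again at arbitrary coupling.

\begin{thm}\label{t:high}
Let $g$ and $b$ be constant and $V=v_1\cos2\pi x_1+v_2\cos2\pi x_2$ with
$v_1,v_2\ne0$. For every $h>0$ with irrational flux, and all $n\in\NN$ outside a
set of density zero, the part of $\Sp(H^h)$ in $[2nhb,(2n+2)hb]$ is a Cantor set.
\end{thm}

\begin{rem}
We do not prove that the whole spectrum is a Cantor set, and $\varepsilon$ in
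Theorem~\ref{t:bottom} is not explicit. The wells along a closed curve studied in
\cite{HK11} are not covered, since some coordinate lines meet the nearby level
curves four times.
\end{rem}

The route from an interval of spectrum to a contradiction, through Kotani theory
\cite{Ko} and Puig's argument, is that of \cite{AJ}. The form of Puig's argument
valid for all frequencies is due to \cite{GJY1}, and our criterion is a two-sided
analogue of the type I condition of that paper. Finite-dimensional cocycles for
operators of infinite range appear in \cite{GJY2,LWYZ,LWWZ}, and monotone frames
in \cite{AK,LXZ}. Proposition~\ref{p:N} is a version of the quantization of the
acceleration \cite{Av,AJS}. We prove all these ingredients in the form in which we
need them. What is new is the criterion for general elements of the rotation
algebra, and its verification for $H^h$, in particular the positivity argument of
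Section~\ref{s:bottom}.

Section~\ref{s:crit} contains the criterion. Theorems~\ref{t:bottom},
\ref{t:semi} and~\ref{t:high} are derived from it in Sections~\ref{s:bottom},
\ref{s:semi} and~\ref{s:high}. One fact on determinants is left to the appendix.

\section{A criterion for Cantor spectrum}\label{s:crit}

\subsection{Main statement}
Fix an irrational $\alpha$ and an integer $d\ge1$. Let $U_\gamma$,
$\gamma\in\ZZ^2$, be unitaries with
\[
U_\gamma U_{\gamma'}=e^{-i\pi\alpha\,\gamma\wedge\gamma'}U_{\gamma+\gamma'}\,,
\qquad \gamma\wedge\gamma'=\gamma_1\gamma_2'-\gamma_2\gamma_1'\,.
\]
Let $\mathfrak A$ be the $C^*$-algebra generated by the sums
$a=\sum a_\gamma U_\gamma$ with $a_\gamma\in M_d(\CC)$. It is simple, and
$\tau(a)=\operatorname{tr}a_0$ is a faithful trace on it. Hence one-sided inverses
are two-sided. Invertibility always refers to $\mathfrak A$. Denote by $\cA_r$ the
Banach algebra of series with $\sum\|a_\gamma\|e^{r|\gamma|}<\infty$. For
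$a\in\cA_r$ and $y\in\RR^2$, $|y|<r$, put
\[
a^y=\sum e^{y\cdot\gamma}a_\gamma U_\gamma\,,\qquad
\partial_ja=\sum\gamma_ja_\gamma U_\gamma\,.
\]
The map $a\mapsto a^y$ is multiplicative and $(a^y)^*=(a^*)^{-y}$. It is
holomorphic for complex $y$ and extends to an automorphism of $\mathfrak A$ for
imaginary $y$. By Cauchy's estimates, the inverse of an invertible $a\in\cA_r$
lies in some $\cA_{r'}$, $r'>0$.

For $\theta\in\TT=\RR/\ZZ$ we have a faithful representation on
$\ell^2(\ZZ,\CC^d)$,
\begin{equation}\label{e:pi}
(\pi_\theta(U_\gamma)u)(n)=e^{-2\pi i\gamma_2(\theta+n\alpha+\gamma_1\alpha/2)}\,u(n+\gamma_1)\,.
\end{equation}
With $(Su)(n)=u(n+1)$, it satisfies
\[
S\pi_\theta(a)S^{-1}=\pi_{\theta+\alpha}(a)\,,\qquad
\pi_\theta(a^y)=e^{-y_1n}\,\pi_{\theta+iy_2/2\pi}(a)\,e^{y_1n}\,.
\]
Let $\chi$ be the indicator function of $\{n\ge0\}$. Summing matrix elements
gives, for $a,c\in\cA_r$,
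\begin{equation}\label{e:tr}
\int_\TT\Tr\big(\pi_\theta(c)[\pi_\theta(a),\chi]\big)\,d\theta=\tau(c\,\partial_1a)\,.
\end{equation}
The \emph{winding vector} of an invertible $a\in\cA_r$ is
\[
\omega(a)=\big(\tau(a^{-1}\partial_1a),\,\tau(a^{-1}\partial_2a)\big)\,.
\]
A trace class difference of two idempotents has integer trace. So \eqref{e:tr}
gives $\omega_1(a)\in\ZZ$, and likewise $\omega_2(a)\in\ZZ$. The vector $\omega$
is locally constant and additive under products, and $\omega(a^*)=-\omega(a)$.

A \emph{monotone family} is a holomorphic map $z\mapsto a(z)\in\cA_r$, defined
near a real interval, such that $a(E)$ is self-adjoint and $a'(E)\le-c<0$ for real
$E$. For $z$ near the interval and $\im z\ne0$, the imaginary part of $a(z)$ is
definite. Hence
\begin{equation}\label{e:nonreal}
\|a(z)^{-1}\|\le C/|\im z|\,,\qquad \omega(a(z))=0\,.
\end{equation}
Let $\Sigma$ be the set of real $E$ for which $a(E)$ is not invertible, and let
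$e_1,e_2$ be the standard basis of $\ZZ^2$.

\begin{thm}\label{t:crit}
Let $a(z)$ be a monotone family. Suppose that, for a real $E_0$, there are
$R_1,R_2\in\,]0,r[$ such that
\begin{equation}\label{e:hyp}
a(E_0)^{R_je_j}\ \text{is invertible with winding vector }e_j\,,\qquad j=1,2\,.
\end{equation}
Then $\Sigma$ is of Cantor type in a neighborhood of $E_0$.
\end{thm}

Condition \eqref{e:hyp} is open in $\cA_r$. For $d=1$ it holds as soon as the
coefficients of $a(E_0)$ satisfy
\begin{equation}\label{e:dom}
|a_{e_j}|e^{R_j}>\sum_{\gamma\ne e_j}|a_\gamma|e^{R_j\gamma_j}\,,\qquad j=1,2\,.
\end{equation}
So the theorem contains the Ten Martini theorem, critical coupling included. It
also shows its stability under all self-adjoint perturbations that are small in
$\cA_r$, for $r$ large.

The automorphism $U_\gamma\mapsto U_{(\gamma_2,-\gamma_1)}$ will be written
$a\mapsto\hat a$. It preserves \eqref{e:hyp} and exchanges the two directions. The
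rest of the section is the proof of Theorem~\ref{t:crit}.

\subsection{Slow solutions}
Put $\ell^2_t=\{u:e^{-tn}u\in\ell^2\}$.

\begin{lem}\label{l:slow}
Let $a\in\cA_r$ and $-r<t_-<t_+<r$, and suppose that both $a^{t_\pm e_1}$ are
invertible. Let $T=\pi_\theta(a)$, let $K_\pm$ be its inverse on
$\ell^2_{t_\pm}$, and let $\cC$ be its kernel in
$\cE=\ell^2_{t_-}+\ell^2_{t_+}$. Then $\Pi=(K_+-K_-)[T,\chi]$ is a projection of
$\cE$ onto $\cC$, and
\[
\dim\cC=\omega_1(a^{t_+e_1})-\omega_1(a^{t_-e_1})\,.
\]
If this number is $0$, then $K_+$ and $K_-$ have the same matrix. If $a=a^*$ and
$t_-=-t_+$, then $\Omega_\theta(u,v)=\langle i[\chi,T]u,v\rangle$ is a
nondegenerate Hermitian form on $\cC$, and
$\Omega_{\theta+\alpha}(Su,Sv)=\Omega_\theta(u,v)$.
\end{lem}

\begin{proof}
The entries of $[T,\chi]$ are $\cO(e^{-r(|n|+|n'|)})$, so it is of trace class
from $\cE$ to $\ell^2_{t_-}\cap\ell^2_{t_+}$. Clearly $T\Pi=0$. For $u\in\cE$ we
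have $\chi u\in\ell^2_{t_+}$ and $(1-\chi)u\in\ell^2_{t_-}$. Applying $K_+T$ to
the first and $K_-T$ to the second gives
\begin{equation}\label{e:Pi}
u=\Pi u+K_+\chi Tu+K_-(1-\chi)Tu\,.
\end{equation}
Thus $\Pi$ is a projection onto $\cC$. Its trace is continuous in $\theta$, and
\eqref{e:tr} gives the dimension. The columns of $K_+-K_-$ belong to $\cC$, which
proves the second statement.

In the self-adjoint case the matrices satisfy $K_+^*=K_-$. For $u\in\cC$ and $f$
finitely supported we get $\langle u,f\rangle=\langle[T,\chi]u,(K_--K_+)f\rangle$,
so $\Omega_\theta$ is nondegenerate. Finally, on $\cC$ the form does not change if
a rapidly decreasing sequence is added to $\chi$. This gives the invariance under
$S$.
\end{proof}

\subsection{The logarithmic determinant}
For $a\in\cA_r$ and $|y|<r$ put
\[
N(y)=\tau(\log|a^y|)=\inf_{\epsilon>0}\tfrac12\,\tau\log(|a^y|^2+\epsilon)\,.
\]

\begin{prop}\label{p:N}
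Suppose that $a^y$ is invertible for some $y$. Then $N$ is finite, and it is
locally the maximum of finitely many affine functions with gradients in $\ZZ^2$.
The element $a^y$ is invertible if and only if $N$ is affine near $y$, and then
$\nabla N(y)=\omega(a^y)$.
\end{prop}

\begin{proof}
By Proposition~\ref{p:app}, $N$ is finite and convex, and $a^y$ is invertible for
almost every $y$. Near such a point $N$ is smooth, with
$\nabla N=\omega(a^y)\in\ZZ^2$. A convex function has locally bounded gradient, so
only finitely many of these affine pieces occur locally, and $N$ is their maximum.

Suppose that $N$ is affine near $y$. Choose a small rectangle around $y$, with
sides parallel to the axes, such that $a^{y'}$ is invertible at the four corners
$y'$. Apply Lemma~\ref{l:slow} along the horizontal sides, and to $\hat a$ along
the vertical ones. It shows that the four series $((a^{y'})^{-1})^{-y'}$ are the
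same series $c$. By convexity of the exponential, $c^y$ converges absolutely, and
it is the inverse of $a^y$.
\end{proof}

We return to the family $a(z)$ and work in a real neighborhood of $E_0$ on which
\eqref{e:hyp} holds. Write $N_E$ for the function attached to $a(E)$. It is finite
and even.

First, $\Sigma$ has no isolated point $E$. Otherwise, by \eqref{e:nonreal},
$a(z)^{-1}$ would have a simple pole at $E$, and $a(E)$ would annihilate the
nonzero residue. The spectral measure of $a(E)$ with respect to $\tau$ would then
have an atom at $0$, and $N_E(0)$ would be $-\infty$.

From now on we suppose that $\Sigma$ contains an interval, and we look for a
contradiction.

\subsection{Construction of Bloch waves}~\\
{\bf Step 1: choice of a direction.}
The number $N_E(0)$ is the supremum of $N_E(y)-y\cdot\omega(a(E)^y)$ over the $y$
for which $a(E)^y$ is invertible. So it is lower semicontinuous in $E$, and the
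sets
\[
\Sigma_j=\{E: N_E(0)\le N_E(R_je_j)-R_j\}\,,\qquad j=1,2\,,
\]
are closed. If $E\in\Sigma$, then $N_E$ is not affine near $0$. Since it is even,
one of its affine pieces through $(0,N_E(0))$ has a gradient $\gamma$ with
$\gamma_j\ge1$ for some $j$, and then $E\in\Sigma_j$. Therefore one of the
$\Sigma_j$, say $\Sigma_1$, contains an interval $I$.

For $E\in I$, the convex function $N_E$ coincides with one affine function both
near $R_1e_1$ and at $0$. Hence it does so near $te_1$ for all $0<t\le R_1$. By
Proposition~\ref{p:N},
\begin{equation}\label{e:segment}
a(E)^{\pm te_1}\ \text{is invertible with winding vector }\pm e_1\qquad(E\in I,\ 0<t\le R_1)\,.
\end{equation}

\noindent{\bf Step 2: a monotone cocycle.}
Fix $E_1$ inside $I$ and a small $\delta>0$, and apply Lemma~\ref{l:slow} with
$t_\pm=\pm\delta$. The space $\cC(z,\theta)$ has dimension two. The projection
$\Pi$ is holomorphic for $z$ in a disc $D$ centered at $E_1$ and $\theta$ in a
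strip around $\TT$. We shrink $D$ freely and write $D^\pm=D\cap\{\pm\im z>0\}$.

Complex vector bundles on a circle are trivial. So $\cC(E_1,\cdot)$ has a
continuous frame in which $\Omega$ has a constant diagonal matrix $J$ with entries
$\pm1$. Approximate this frame by a trigonometric polynomial and apply
$\Pi(z,\theta)$. We get a holomorphic frame whose Gram matrix $Q$, continued
holomorphically from real $(z,\theta)$, is close to $J$. Multiplying by
$(JQ)^{-1/2}$ gives a holomorphic frame $\Psi(z,\theta):\CC^2\to\cC(z,\theta)$
with Gram matrix $J$ for real $(z,\theta)$. Define $A_z$ by
\begin{equation}\label{e:A}
S\Psi(z,\theta)=\Psi(z,\theta+\alpha)A_z(\theta)\,.
\end{equation}
Then $A^*JA=J$ for real $(z,\theta)$. We claim that $\Psi$ can be chosen so that,
for real $\theta$,
\begin{equation}\label{e:mono}
\pm(A_z^*JA_z-J)\ge c\,|\im z|\,,\qquad z\in D^\pm\,.
\end{equation}

Let $p(n)$ be the multiple of $e^{-4\delta|n|}$ with sum $1$, and let
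$\tilde\chi(n)=\sum_{j\le n}p(j)$. A dot denotes $\partial_z$ at $E_1$. Put
$Y=\Psi^*\,i[\tilde\chi,T]\,\dot\Psi$. Differentiate \eqref{e:A} and multiply on
the left by $(S\Psi(\theta))^*\,i[\tilde\chi,T(\theta+\alpha)]$. Using
$S^{-1}\tilde\chi S=\tilde\chi-p$ and $T\dot\Psi=-\dot T\Psi$, we obtain
\[
iA^*J\dot A=-\Psi^*p\,\dot T\,\Psi+iY(\theta)-A^*\,iY(\theta+\alpha)\,A\,.
\]
The left side is Hermitian. Since $p^{1/2}\dot Tp^{-1/2}=\dot T+\cO(\delta)$, the
first term on the right has positive definite real part when $\delta$ is small.
Let $Y_1=\re(iY)$, and replace $\Psi$ by $\Psi\exp(i(z-E_1)JY_1)$. This keeps the
Gram matrix and makes $\re(iY)$ vanish. Then $iA^*J\dot A>0$, and \eqref{e:mono}
follows by Taylor's formula.

Let $z\in D^+$. If $J$ were definite, \eqref{e:mono} would force all elements of
$\cC$ to decay exponentially at one and the same end of $\ZZ$. But by
\eqref{e:nonreal} and Lemma~\ref{l:slow}, applied to $(0,\delta)$ and
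$(-\delta,0)$, those which are square summable at a given end form a line. So we
may take $J=\operatorname{diag}(1,-1)$.

\smallskip
\noindent{\bf Step 3: analytic continuation.}
Let $A_z$ act on $\xi\in\CC$ through the line spanned by $(1,\xi)$. For real $z$ it
is a hyperbolic isometry of the unit disc. By \eqref{e:mono}, $A_z^{\pm1}$ is a
strict contraction of the disc for $z\in D^\pm$. So for nonreal $z$ there is a
unique continuous $m(z,\cdot)$ with $|m|<1$ and
\begin{equation}\label{e:m}
A_z(\theta)\begin{pmatrix}1\\ m(z,\theta)\end{pmatrix}
=\zeta(z,\theta)\begin{pmatrix}1\\ m(z,\theta+\alpha)\end{pmatrix}.
\end{equation}
It is a limit of iterates. Hence it is holomorphic in $z$ and, locally uniformly
in nonreal $z$, holomorphic in $\theta$ in a strip.

Let $A_z^{(n)}$, $n\in\ZZ$, be the iterates of the cocycle. Its Lyapunov exponent
\[
L(z)=\lim_{n\to+\infty}\frac1n\int_\TT\log\|A_z^{(n)}\|\,d\theta
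\]
is subharmonic and bounded. By \eqref{e:segment} and Lemma~\ref{l:slow}, for real
$z$ the elements of $\cC$ are $\cO(e^{t|n|})$ for every $t>0$. So $L\le0$ on the
real axis. The maximum principle gives $L(E+i\eta)\le C\eta$ for small $\eta>0$.
By \eqref{e:mono}, at $z=E+i\eta$,
\[
\int_\TT\log\Big(1+\frac{c\eta}{1-|m|^2}\Big)d\theta\le2\int_\TT\log|\zeta|\,d\theta\le2C\eta\,.
\]
Let $m_\pm(E,\theta)=m(E\pm i0,\theta)$. Dividing by $\eta$ and using Fatou's
lemma, we find $|m_+|<1$ almost everywhere.

We show that $m_+=m_-$ by an argument of Breimesser and Pearson \cite{BP}. Fix
$\theta$ and $|\xi|<1$. The functions
\[
z\mapsto A_z^{(-n)}(\theta)\cdot\xi-m(z,\theta-n\alpha)
\]
are bounded and holomorphic in $D^-$ and tend to $0$ there as $n\to+\infty$. So
their boundary values tend weakly to $0$ on $D\cap\RR$. For real $E$ the iterates
are isometries. Hence $\xi$ may be replaced by any measurable function of $E$ with
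values in the open disc: approximate it, uniformly in the hyperbolic metric, by
functions with countably many values. Take $\xi=m_+(E,\theta)$, and use the
invariance of $m_+$. For a bounded test function $\varphi$, the function
\[
M(\theta)=\int\varphi(E)\,(m_+-m_-)(E,\theta)\,dE
\]
then satisfies $M(\theta-n\alpha)\to0$ for almost every $\theta$. By dominated
convergence $\int|M|=0$. Thus $m_+=m_-$ almost everywhere.

By Morera's theorem, the Fourier coefficients $\hat m_j(z)$ extend holomorphically
to $D$. They are bounded by $1$ on $D$ and are $\cO(e^{-c|j|})$ on a small disc in
$D^+$. By the two-constants theorem they decay exponentially on compact subsets of
$D$. So, after shrinking, $m$ is holomorphic on the product of $D$ and a strip. For
real $\theta$ the maximum principle gives $|m|<1$, and \eqref{e:m} holds
throughout. Put $m^\#(z,\theta)=\overline{m(\bar z,\bar\theta)}$ and
\[
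\psi_+=(1-mm^\#)^{-1/2}\,\Psi\begin{pmatrix}1\\m\end{pmatrix},\qquad
\psi_-=(1-mm^\#)^{-1/2}\,\Psi\begin{pmatrix}m^\#\\1\end{pmatrix}.
\]
For real $(z,\theta)$ these two solutions have Gram matrix $J$ with respect to
$\Omega$. Moreover
\begin{equation}\label{e:bloch}
S\psi_\pm(z,\theta)=\zeta_\pm(z,\theta)\,\psi_\pm(z,\theta+\alpha)\,,
\end{equation}
where $\zeta_\pm$ is holomorphic and has modulus one for real $(z,\theta)$.

\smallskip
\noindent{\bf Step 4: the multipliers have degree zero.}
Let $d_\pm$ be the degree of $\theta\mapsto\zeta_\pm$. Take $z\in D^+$ close to
$E_1$, and put $l_\pm=\int_\TT\log|\zeta_\pm|\,d\theta$. By \eqref{e:mono},
\begin{equation}\label{e:lpm}
-\delta<l_-<0<l_+<\delta\,.
\end{equation}
On the line $\im\theta=y_2/2\pi$ the mean of $\log|\zeta_+|$ is
$y_1:=l_+-d_+y_2$. By \eqref{e:bloch}, $e^{-y_1n}\psi_+$ is then a null vector of
$\pi_{\re\theta}(a(z)^y)$ with subexponential growth. So $a(z)^y$ is not invertible
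at $y=(l_+-d_+y_2,y_2)$, for all small $y_2$.

On the other hand, the function $N$ of $a(z)$ has gradient $0$ near $0$ and
gradient $e_1$ near $\delta e_1$. Its slopes along horizontal lines are integers.
So it has the form $\max(c_0,c_1+y_1)$ on a thin rectangle around
$[0,\delta]e_1$. By Proposition~\ref{p:N}, the points of noninvertibility in this
rectangle lie on a vertical line. Hence $d_+=0$, and in the same way $d_-=0$.

\subsection{Construction of approximate eigenfunctions}~\\
{\bf Step 5: a resonant energy.}
We can now write $\zeta_\pm=e^{2\pi i\phi_\pm}$, with $\phi_\pm$ holomorphic,
periodic in $\theta$ and real for real arguments. By \eqref{e:lpm}, the function
$\int_\TT(\phi_+-\phi_-)\,d\theta$ of $z$ is not constant. So it takes a value in
$\ZZ+\alpha\ZZ$ at some real $E\in D$. Fix this $E$. Multiplying $\psi_-$ by a
power of $e^{2\pi i\theta}$, we arrange that $\phi_+$ and $\phi_-$ have the same
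mean $\vartheta$.

Let $q\to\infty$ through the denominators of the convergents of $\alpha$. Then
$|e^{2\pi ij\alpha}-1|\ge1/q$ for $0<|j|<q$. Put
\[
g_\pm(\theta)=\sum_{0<|j|<q}\frac{\hat\phi_{\pm,j}}{e^{2\pi ij\alpha}-1}\,e^{2\pi ij\theta}\,.
\]
This function is real on $\TT$. By dominated convergence it is $o(q)$ on a fixed
strip. The solutions $\tilde\psi_\pm=e^{2\pi ig_\pm}\psi_\pm$ satisfy
\eqref{e:bloch} with a multiplier $e^{2\pi i\vartheta}+\cO(e^{-cq})$ of modulus
one. Let $f_\pm(\theta)\in\CC^d$ be the value of $\tilde\psi_\pm(\theta)$ at
$n=0$. It is bounded on $\TT$ and is $e^{o(q)}$ on the strip. For real $\theta$,
\begin{equation}\label{e:wave}
\tilde\psi_\pm(\theta)(n)=e^{2\pi in\vartheta}f_\pm(\theta+n\alpha)+\cO(|n|e^{-cq})\,.
\end{equation}

Let $u_\pm\in\ell^2$ be the sequence of Fourier coefficients of $f_\pm$, and let
$\hat T=\pi_\vartheta(\hat a(E))$. Insert \eqref{e:wave} in the row $n=0$ of the
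equation $\pi_\theta(a(E))\tilde\psi_\pm=0$, and take Fourier coefficients using
\eqref{e:pi}. We get
\begin{equation}\label{e:quasi}
\|\hat Tu_\pm\|=\cO(e^{-cq})\,,\qquad\|u_\pm\|=\cO(1)\,,\qquad|u_\pm(n)|\le e^{o(q)-c|n|}\,.
\end{equation}
Next insert \eqref{e:wave} in $\Omega_\theta$ and integrate over $\theta$. This
shows that $u_+,u_-$ have Gram matrix $J+o(1)$ for the bounded Hermitian form on
$\ell^2$ given by $-i\pi_\vartheta(\widehat{\partial_1a(E)})$. Consequently
\begin{equation}\label{e:indep}
\|c_+u_++c_-u_-\|\ge c>0\qquad\text{whenever }|c_+|^2+|c_-|^2=1\,.
\end{equation}

\noindent{\bf Step 6: the contradiction.}
By \eqref{e:hyp}, Lemma~\ref{l:slow} applies to $\hat T$ with $t_\pm=\pm R_2$. It
gives a space $\hat\cC\subset\hat\cE$ of dimension two, a projection $\hat\Pi$ and
a nondegenerate form $\hat\Omega$. None of them depends on $q$. For
$u,u'\in\{u_+,u_-\}$, formulas \eqref{e:Pi} and \eqref{e:quasi} give
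$\|u-\hat\Pi u\|_{\hat\cE}=\cO(e^{-cq})$ and
\[
\hat\Omega(u,u')=i\langle\chi\hat Tu,u'\rangle-i\langle\chi u,\hat Tu'\rangle=\cO(e^{-cq})\,.
\]
So the Gram matrix of $\hat\Pi u_+,\hat\Pi u_-$ is $\cO(e^{-cq})$. Since
$\dim\hat\cC=2$ and $\hat\Omega$ is nondegenerate, the determinant of these two
vectors in a fixed basis is $\cO(e^{-cq})$. Hence some $u=c_+u_++c_-u_-$ with
$|c_+|^2+|c_-|^2=1$ has $\|u\|_{\hat\cE}=\cO(e^{-cq/2})$, and so
\[
|u(n)|\le Ce^{R_2|n|-cq/2}\,.
\]
Use this bound for $|n|\le cq/4R_2$, and \eqref{e:quasi} for the other $n$. We get
$\|u\|\to0$, which contradicts \eqref{e:indep}. Theorem~\ref{t:crit} is proved.

\section{The bottom of the spectrum}\label{s:bottom}
Here we prove Theorem~\ref{t:bottom}. Put $\alpha=B/2\pi h$ and
$E_0=\lambda_0(H^h)$. If $V=0$, then $E_0\ge h\min b>0$. So in both cases of the
theorem the function $w(E_0-V)$ is of positive type. In particular it is even in
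each variable.

\subsection{Reduction to the lattice}\label{s:red}
Use the gauge ${\bf A}=\frac B2(x_1dx_2-x_2dx_1)$. The magnetic translations
$T_\gamma u(x)=e^{i\pi\alpha\,\gamma\wedge x}u(x-\gamma)$ commute with $P(z)$. Cut
the cell $]-\frac12,\frac12[^2$ into $d$ equal squares, with normalized indicator
functions $\varphi_1,\dots,\varphi_d$. Define an isometry
$\Phi:\ell^2(\ZZ^2,\CC^d)\to L^2(\RR^2,dx)$ by
$\Phi\xi=\sum\xi_j(\gamma)T_\gamma\varphi_j$.

Let $r>0$ be arbitrary. Choose $\kappa$ large, and then $d$ large. By Poincar\'e's
inequality on the small squares,
\[
\re\,e^{f}\big(P(z)+\kappa\Phi\Phi^*\big)e^{-f}\ge1
\]
for $z$ near $E_0$ and all real $f$ with $|\nabla f|\le r+1$. So
$\cR(z)=(P(z)+\kappa\Phi\Phi^*)^{-1}$ exists and decays off the diagonal at the
rate $r+1$. Put
\[
a(z)=1-\kappa\,\Phi^*\cR(z)\Phi\,.
\]
Since $\cR$ commutes with the $T_\gamma$, we have $a(z)\in\cA_r$, where
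$(U_\beta\xi)(\gamma)=e^{-i\pi\alpha\,\gamma\wedge\beta}\xi(\gamma+\beta)$. The
operator $H^h-z$ is invertible if and only if $a(z)$ is.

We have $a'(E)=-\kappa\Phi^*\cR w\cR\Phi$. Build $\Phi_1$ like $\Phi$ from smooth
functions supported in the small squares, normalized so that $\Phi_1^*\Phi=1$.
Then $((P+\kappa\Phi\Phi^*)\Phi_1)^*\cR\Phi=1$, so $\cR\Phi$ is bounded below. Thus
$a(z)$ is a monotone family. A periodic perturbation of $g,{\bf A},V$ which is
small in $C^0$ changes the weighted quadratic forms slightly, and so changes $a(z)$
slightly in $\cA_r$. It is therefore enough to prove \eqref{e:hyp} for the
unperturbed operator. The two directions play the same role, and we treat $j=1$.

The antiunitary map $u\mapsto\bar u(x_1,-x_2)$ commutes with $P(E_0)$ and permutes
the $\varphi_j$. It induces an antilinear automorphism of $\cA_r$ which fixes
$a(E_0)^{Re_1}$ and reverses the sign of $\omega_2$. So $\omega_2(a(E_0)^{Re_1})=0$
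whenever this element is invertible.

The maps $u\mapsto\Phi^*u$ and $\xi\mapsto\kappa\cR\Phi\xi$ are mutually inverse
between the solutions of $P(E_0)u=0$ and those of $a(E_0)\xi=0$. They preserve
exponential rates smaller than $r$. The condition $T_{e_2}u=e^{2\pi i\theta}u$
amounts to $\xi(\gamma)=e^{-i\pi\alpha\gamma_1\gamma_2-2\pi i\theta\gamma_2}v(\gamma_1)$,
and $a$ acts on $v$ as $\pi_\theta(a)$. Pass to the gauge $Bx_1dx_2$, and write
$u=\sum u_n(x)e^{2\pi i(n-\theta)x_2}$ with $x=x_1$. Up to a positive factor,
$P(E_0)$ becomes the real operator
\begin{equation}\label{e:L}
(L_\theta u)_n=-u_n''+c_0(\theta+\alpha x-n)^2u_n-\sum_mW_{n-m}(x)\,u_m
\end{equation}
on $\RR\times\ZZ$, with $c_0>0$. The convolution by $W(x)$ is bounded and periodic
in $x$. The hypotheses give
\[
W_j=W_{-j}\ge0\quad(j\ne0)\,,\qquad W_1>0\,,\qquad L_\theta\ge0\,.
\]
So $L_\theta+s$ obeys the maximum principle for $s>0$. This is the reason for the
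assumption of positive type.

For $j\in\ZZ$ put $n_j=\lfloor\theta+\alpha j\rfloor$ and $p_j=(j,n_j)$. Let
$\|u\|_j$ be the $L^2$ norm of $u$ on $[j-1,j+1]\times\ZZ$, and let
$X_M=\{(x,n):|\theta+\alpha x-n|\le M\}$. The translation by $p_j$ only changes
$\theta$. Since $L_\theta$ comes from an elliptic operator on a cylinder, the usual
local estimates hold uniformly in $\theta$ and $j$. For two solutions of the same
equation, the Wronskian $\sum_n(u_n'v_n-u_nv_n')$ is constant in $x$.

\subsection{Green functions}

\begin{lem}\label{l:harnack}
Let $0<s\le1$ and $i<l\le+\infty$. Let $f$ be the Dirichlet Green function of
$L_\theta+s$ on $\{x<l\}$ with pole $p_i$. With constants independent of
$\theta,s,i,l$, the following hold for $j<l$.
\begin{enumerate}
\item $f(p)\le C_Me^{C_0|x-j|}f(p_j)$ for $p=(x,n)\in X_M$, where $C_0$ does not
depend on $M$. If $x\le l-1$, then $p$ and $p_j$ may be exchanged.
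\item $\|f\|_j\le Cf(p_j)$.
\item If $l$ is finite and $i\le l-2$, then $-\partial_xf(l)/f(p_{l-1})$ belongs to
\[
\cK_l=\{\varphi\in\ell^2(\ZZ):\ \varphi\ge0\,,\ \|\varphi\|\le C_1\,,\ \varphi_{n_l}\ge1/C_1\}\,.
\]
\end{enumerate}
\end{lem}

\begin{proof}
Near $X_M$ we have $-f_n''+Cf_n\ge c(f_{n+1}+f_{n-1})\ge0$. Comparison with
hyperbolic sines gives $f_n(x)\le Cf_n(x_0)$ for $|x-x_0|\le1$, and then
$f_{n\pm1}(x_0)\le Cf_n(x_0)$, provided $x_0\le l-1$. We go from $p_j$ to $p_{j+1}$
in a bounded number of such steps, inside a fixed $X_M$. This proves (1). The same
comparison gives $f(p_i)\ge c$ and the lower bound in (3).

For (2), write
\[
(L_\theta+s+c_0M^21_{X_M})f=c_0M^21_{X_M}f+\delta_{p_i}\,.
\]
The operator on the left is at least $-\partial_x^2+c_0M^2-C$. For large $M$ its
inverse decays at the rate $C_0+1$. Now apply (1), together with
$1\le Cf(p_i)$. The upper bound in (3) follows from (2) and elliptic regularity at
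the boundary.
\end{proof}

The same chain of inequalities shows that a nonnegative solution on
$\RR\times\ZZ$ is either zero or everywhere positive. Let $\cG_s$ be the Green
function on the whole of $\RR\times\ZZ$, and put $g_s(i,j)=\cG_s(p_i,p_j)$. By the
maximum principle, any $F\ge0$ with $(L_\theta+s)F\ge0$ satisfies
\begin{equation}\label{e:super}
F(p_j)\ge F(p_i)\,\frac{g_s(i,j)}{g_s(i,i)}\ge c_sF(p_i)\,g_s(i,j)\,.
\end{equation}

\begin{lem}\label{l:rate}
There is a strictly increasing function $\beta$ on $]0,1]$ with positive values
such that, for each $s$ and uniformly in $\theta$,
\[
g_s(i,j)=e^{-\beta(s)|i-j|+o(|i-j|)}\,.
\]
\end{lem}

\begin{proof}
Let $i<j<l$. The Wronskian of $\cG_s(p_i,\cdot)$ and $\cG_s(p_l,\cdot)$ at $x=j$ is
$\pm g_s(i,l)$. By Lemma~\ref{l:harnack}(2) and \eqref{e:super},
\begin{equation}\label{e:mult}
c_s\,g_s(i,j)g_s(j,l)\le g_s(i,l)\le C\,g_s(i,j)g_s(j,l)\,.
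\end{equation}
So $\log g_s(0,n)$ is, up to a bounded error, an additive cocycle over the rotation
by $\alpha$. It is bounded and piecewise continuous in $\theta$ for each $n$.
Unique ergodicity gives the uniform limit $\beta(s)\ge0$.

For $s<\sigma$ we have $\cG_s=\sum_{m\ge0}(\sigma-s)^m\cG_\sigma^{m+1}$. In the
kernel of $\cG_\sigma^{m+1}$, keep only intermediate points in the unit segments
around $p_{j_1},\dots,p_{j_m}$, with $0<j_1<\dots<j_m<l$. By
Lemma~\ref{l:harnack}(1) and \eqref{e:mult},
\[
g_s(0,l)\ge\sum_m\binom{l-1}m\big(c(\sigma-s)\big)^mg_\sigma(0,l)
=\big(1+c(\sigma-s)\big)^{l-1}g_\sigma(0,l)\,.
\]
Hence $\beta(s)<\beta(\sigma)$.
\end{proof}

Put $\beta_0=\lim_{s\to0}\beta(s)$.

\subsection{Solutions which change sign}
We call a real solution $u$ \emph{balanced at $j$} if $u(j)\in\ell^2(\ZZ)$ is
orthogonal to some element of $\cK_j$. The set $\cK_j$ is weakly compact, so this
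property passes to limits. The next lemma is the main point. It says that
solutions which change sign on every cross-section must grow definitely faster
than the positive ones.

\begin{lem}\label{l:kato}
There is $\sigma\in\,]0,1]$ with the following property. Let $0\le s\le\sigma$ and
$R<\beta(\sigma)$. If a real solution of $(L_\theta+s)u=0$ is balanced at every
$j$ and satisfies $\|u\|_j=\cO(e^{R|j|})$, then $u=0$.
\end{lem}

\begin{proof}
Since $W_j\ge0$ for $j\neq0$, Kato's inequality shows that
$\nu=-(L_\theta+s)|u|$ is a nonnegative measure. Let $\chi_{j,l}\geq0$ be the
translate by $p_j$ of a cut-off function equal to $1$ for $|x|,|n|\le l$ and
increasing with $l$. We claim that for each $\epsilon>0$ there is $l$, independent
of $\theta$, $j$, $u$ and $s\in[0,1]$, such that
\begin{equation}\label{e:local}
\|u\|_j\le l\,\nu(\chi_{j,l})+\epsilon\sum_ie^{-(C_0+1)|i-j|}\|u\|_i
\end{equation}
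for all solutions balanced at $j$.

Otherwise, after translation and normalization, there are counterexamples for all
$l$ with $j=0$, $\theta\in[0,1[$ and $\|u\|_0=1$. They are locally bounded, so a
subsequence converges to a nonzero solution $u$ which is balanced at $0$ and has
$\nu=0$. Then $|u|+u$ and $|u|-u$ are nonnegative solutions. So $u$ has a strict
sign everywhere, and cannot be balanced. This proves the claim.

Let $\psi=\cG_\sigma(p_0,\cdot)$, with $\sigma\in\,]0,1]$ to be chosen. By
Lemma~\ref{l:rate}, the sum $Z=\sum_j\psi(p_j)\|u\|_j$ is finite. Multiply
\eqref{e:local} by $\psi(p_j)$ and sum over $j$. By Lemma~\ref{l:harnack}(1), the
last term is absorbed for a fixed small $\epsilon$, and
$\sum_j\psi(p_j)\chi_{j,l}\le C\psi$. Hence $Z\le C\nu(\psi)$. On the other hand,
integration by parts and Lemma~\ref{l:harnack}(2) give
\[
\nu(\psi)=(\sigma-s)\int|u|\psi-|u(p_0)|\le C\sigma Z\,.
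\]
The constants do not depend on $\sigma$. So $Z=0$ if $\sigma$ is small enough.
\end{proof}

\subsection{End of the proof}
By Lemma~\ref{l:rate} we can fix $R$ with $\beta_0<R<\beta(\sigma)$. We carry out
the reduction of Section~\ref{s:red} with $r>R$.

\smallskip
\noindent{\bf Step 1: invertibility.}
We first show that a solution of $L_\theta u=0$ with $\|u\|_j=\cO(e^{Rj})$ for all
$j\in\ZZ$ must vanish. We may assume that $u$ is real.

Fix $l$. Normalize the Green functions on $\{x<l\}$ by $f(p_{l-1})=1$, and let
$i\to-\infty$ and $s\to0$. By Lemma~\ref{l:harnack}, a subsequence converges to a
solution $\phi\ge0$ of $L_\theta\phi=0$ on $\{x<l\}$. It satisfies $\phi(l)=0$,
$\varphi:=-\partial_x\phi(l)\in\cK_l$ and $\|\phi\|_j\le C\phi(p_j)$. Extend $\phi$
by zero. For $s>0$, the function $F=\phi+\cG_s(\varphi\,\delta_{x=l})$ is
nonnegative and $(L_\theta+s)F=s\phi\ge0$. So \eqref{e:super} gives
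$\phi(p_j)\le C_s/g_s(j,l)$.

Choose $s$ with $\beta(s)<R$. Then the Wronskian of $u$ and $\phi$ tends to $0$ at
$-\infty$. Evaluating it at $x=l$, we find that $u(l)$ is orthogonal to $\varphi$.
Thus $u$ is balanced at every $l$, and $u=0$ by Lemma~\ref{l:kato}.

It follows that none of the operators $T=\pi_\theta(a(E_0)^{Re_1})$ has a nonzero
bounded null vector. By translation and compactness,
$\|v\|_\infty\le C\|Tv\|_\infty$ for all bounded $v$. Apply this to
$e^{-t|n-j|}v$, with $t>0$ small. We get
$|v(j)|\le C\sup_ne^{-t|n-j|}|Tv(n)|$, so $T$ is bounded below on $\ell^2$. Hence
$a(E_0)^{Re_1}$ is invertible.

\smallskip
\noindent{\bf Step 2: the winding number.}
For small $s>0$, let $a_s$ be the matrix built from the operator corresponding to
$L_\theta+s$. It is self-adjoint and invertible, so $\omega(a_s)=0$. It is close to
$a(E_0)$ in $\cA_r$. By Lemma~\ref{l:slow}, $\omega_1(a(E_0)^{Re_1})$ is therefore
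the dimension of the space $\cC_s$ of solutions of $(L_\theta+s)u=0$ such that $u$
is square integrable at $-\infty$ and $e^{-Rx}u$ is square integrable at
$+\infty$. We take $s\le\sigma$ with $\beta(s)<R$.

A limit of $\cG_s(p_i,\cdot)/g_s(i,0)$ as $i\to+\infty$ is a positive solution. It
belongs to $\cC_s$ by \eqref{e:mult} and Lemmas~\ref{l:harnack} and~\ref{l:rate}.
So $\dim\cC_s\ge1$.

Suppose that $\dim\cC_s\ge2$. For each $i$ there is a real $u\in\cC_s$ of norm one
with $u(p_i)=0$. Green's formula on $\{x<l\}$ expresses $u(p_i)$ as the scalar
product of $u(l)$ with $-\partial_xf(l)$, where $f$ is as in
Lemma~\ref{l:harnack}. So $u$ is balanced at every $l\ge i+2$. Letting
$i\to-\infty$ in the finite-dimensional space $\cC_s$, we obtain a nonzero solution
which is balanced everywhere. This contradicts Lemma~\ref{l:kato}.

Thus $\omega(a(E_0)^{Re_1})=e_1$. Condition \eqref{e:hyp} holds, and
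Theorem~\ref{t:bottom} follows from Theorem~\ref{t:crit}.

\section{Magnetic wells in the semiclassical limit}\label{s:semi}

\subsection{Guiding center variables}\label{s:guide}
Put
\[
Z_j=(hB)^{-1/2}\nabla^h_j\,,\qquad X_1=x_1-\nabla^h_2/B\,,\qquad X_2=x_2+\nabla^h_1/B\,.
\]
Then $[Z_1,Z_2]=i$, $[X_1,X_2]=-ih/B$, and the $X_j$ commute with the $Z_j$.
Accordingly $L^2(\RR^2)=\mathcal H\otimes L^2(\RR)$, with the $Z_j$ acting in
$\mathcal H$, and
\[
e^{2\pi i\gamma\cdot x}=D_\gamma\otimes U_\gamma\,,\qquad
D_\gamma=e^{2\pi i\sqrt{h/B}\,(\gamma_1Z_2-\gamma_2Z_1)}\,,\qquad
U_\gamma=e^{2\pi i\gamma\cdot X}\,.
\]
The $U_\gamma$ satisfy the relations of Section~\ref{s:crit} with
$\alpha=-2\pi h/B$. This is the algebra used in the last two sections. The
operation $a\mapsto a^y$ replaces $x$ by $x-iy/2\pi$ in the coefficients of a
differential operator.

\subsection{Proof of Theorem~\ref{t:semi}}
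By compactness it suffices to work near one simple number $\mu_0$. Let
$\Lambda=(Z_1^2+Z_2^2)^{1/2}$, and let $Q$ be the projection on its first $d$
eigenvectors. Put
\[
\mathcal L=(hB)^{-1}P(h\mu)+\kappa Q=\sum Z_iG^{ij}(x)Z_j-\mu w(x)/B+\kappa Q\,.
\]
For $\kappa$ and $d$ large, $\re\mathcal L^y\ge c\Lambda^2$ for all $h$ and all
complex $y$ with $|\re y|<2\pi\rho$. Set $a_h(\mu)=1-\kappa Q\mathcal L^{-1}Q$. For
each $h$ this is a monotone family, since
$a_h'=-\kappa Q\mathcal L^{-1}(w/B)\mathcal L^{-1}Q$ and $\mathcal LQ$ is bounded.
It is invertible exactly when $h\mu\notin\Sp(H^h)$.

The operator $\mathcal M=\Lambda^{-1}\mathcal L\Lambda^{-1}$ is a series in the
$U_\gamma$ with exponentially decaying coefficients, which are bounded operators in
$\mathcal H$. They converge strongly as $h\to0$, because $D_\gamma\to1$ strongly.
For a small $t>0$ we have $\|1-t\mathcal M^y\|\le1-ct$, so
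$\mathcal M^{-1}=t\sum_m(1-t\mathcal M)^m$. Taking the limit term by term and using
Cauchy's estimates, we obtain $a_h\to a_0$ in $\cA_r$ for every $r<2\pi\rho$,
uniformly in $\mu$. Here $a_0$ is the Fourier series of the matrix function
\[
a_0(x)=1-\kappa Q\Big(\sum G^{ij}(x)Z_iZ_j-\mu w(x)/B+\kappa Q\Big)^{-1}Q\,,
\]
in which $x$ is now a parameter.

If $\re G>0$ and $\det G=1$, the quadratic operator $\sum G^{ij}Z_iZ_j$ has the
algebraically simple eigenvalues $2k+1$, $k\ge0$ (see \cite{Sj}). Since $\det a_0$
is a perturbation determinant, it equals $F_\mu$ times a holomorphic function
without zeros in the tube. That function is real for real $x$, so its winding
numbers vanish. Therefore
\[
\tilde a_0(x)=a_0(x_1-i\rho_1(x_2),x_2)
\]
is invertible on the torus, and its determinant has winding numbers $(1,0)$. We may
assume that $\rho_1$ is a trigonometric polynomial.

Put $R_1=2\pi\int_0^1\rho_1$, and let $f$ be periodic with $f'=2\pi\rho_1-R_1$.
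Consider
\[
\tilde a_h=e^{f(X_2)/\alpha}\,a_h^{R_1e_1}\,e^{-f(X_2)/\alpha}\,.
\]
The conjugation multiplies $U_\gamma$ by
\[
\exp\frac{f(X_2)-f(X_2-\gamma_1\alpha)}\alpha\,,
\]
which tends to $e^{\gamma_1f'(X_2)}$. By dominated convergence,
$\tilde a_h\to\tilde a_0$ in $\cA_{r'}$ for small $r'>0$. For the same reason, the
product in $\mathfrak A$ of $\tilde a_h$ with the Fourier series of
$\tilde a_0^{-1}$ tends to $1$. So for small $h$ the element $\tilde a_h$ is
invertible with winding vector $e_1$, and hence so is $a_h^{R_1e_1}$. The second
direction is treated in the same way, and Theorem~\ref{t:crit} applies.

The argument with $\rho_1=0$ also shows the following. If $F_\mu$ has no real zero,
then $h\mu\notin\Sp(H^h)$ for small $h$, locally uniformly in $\mu$.

\subsection{Proof of Corollary~\ref{c:semi}}
(1) We have $\Sp(H^h)\subset[hb_0,+\infty[$, and the set of simple numbers is open.
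So it is enough to show that $b_0=B/w(0)$ is simple. Fix a real $x_2$. Then
\[
w(it,x_2)=\hat w_0(x_2)+2\sum_{n\ge1}\hat w_n(x_2)\cosh2\pi nt
\]
increases with $t\ge0$, and equals $w(0)=\max w$ at a unique $t_0(x_2)\ge0$. In the
strip $|\im x_1|\le t_0$ we have $\re w\le w(0)$, with equality only at
$x_1=\pm it_0$ modulo $\ZZ$. So $F_{b_0}$ has exactly two zeros there, counted with
multiplicity. Take $\rho_1=t_0+\epsilon$ with $\epsilon$ small. The winding number
in $x_1$ is $1$, by the argument principle and symmetry under conjugation. The
winding number in $x_2$ is $0$, because the function is even in $x_2$. The other
direction is the same.

(2) In the coordinates
\[
\tilde x_1=x_1+\frac{\epsilon v_1\sin2\pi x_1}{2\pi(B+\epsilon v_2\cos2\pi x_2)}\,,\qquad
\tilde x_2=x_2+\frac{\epsilon v_2\sin2\pi x_2}{2\pi B}
\]
we have ${\bf B}=B\,d\tilde x_1\wedge d\tilde x_2$. On any fixed tube,
$G=1+\cO(\epsilon)$ and
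\[
b=B+\epsilon(v_1\cos2\pi\tilde x_1+v_2\cos2\pi\tilde x_2)+\cO(\epsilon^2)\,.
\]
If $\mu\le C$ and $F_\mu$ has a real zero, then $\mu=(2k+1)B+\cO(\epsilon)$ for some
$k$. Take for $\rho_j$ a large constant, and then $\epsilon$ small. On the $j$-th
shifted torus, the $k$-th factor of $F_\mu$ is dominated by its term in
$e^{2\pi i\tilde x_j}$, and the other factors are close to nonzero constants. So
these $\mu$ are simple. The remaining $\mu\le C$ are covered by the last remark of
the preceding subsection.

\section{High Landau levels}\label{s:high}
We prove Theorem~\ref{t:high}, in the variables of Section~\ref{s:guide}. Now $h$ is
fixed, and $H^h=H_0+V$, where $H_0$ is a harmonic oscillator in $\mathcal H$. Its
eigenvalues are $E_n=(2n+1)hb$, and we denote its eigenprojections by $P_n$. For
$\gamma=\pm e_j$, the matrix element of $D_\gamma$ between the levels $n$ and
$n+\nu$ has modulus $|\Lambda_n^\nu(\xi_j)|$, for a fixed $\xi_j>0$. Here
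\[
\Lambda_n^\nu(\xi)=\Big(\frac{n!}{(n+\nu)!}\Big)^{1/2}\xi^{\nu/2}e^{-\xi/2}L_n^{(\nu)}(\xi)
\]
is the normalized Laguerre function. The diagonal element is
$\Lambda_n^0(\xi_j)$, and Fej\'er's formula \cite[Theorem 8.22.1]{Sz} reads
\begin{equation}\label{e:fejer}
\Lambda_n^0(\xi)=\pi^{-1/2}(n\xi)^{-1/4}\cos\big(2\sqrt{n\xi}-\pi/4\big)+\cO(n^{-3/4})\,.
\end{equation}

We also need the bound $\Lambda_n^\nu(\xi_j)=\cO(n^{-1/4})$ for
$0\le\nu\le3n^{1/3}$. The function $f(t)=t^{1/2}\Lambda_n^\nu(t^2)$ has
$\int_0^\infty f^2=1/2$ and solves $f''+qf=0$, with
\[
q=4n+2\nu+2-t^2+(1/4-\nu^2)t^{-2}
\]
(see \cite[(5.1.2)]{Sz}). On $[\sqrt{\xi_j},\sqrt n]$ we have $q\asymp n$, and
$\log q$ has bounded variation. So $f^2+f'^2/q$ varies there by a bounded factor,
and it is comparable to the local means of $f^2$. Hence it is $\cO(n^{-1/2})$,
which is the desired bound.

Let $Q_n=1-P_n$. For $|z-E_n|\le hb$ put $\Delta=|H_0-z|^{-1/2}Q_n$. Its eigenvalue
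on the level $m\neq n$ is $\cO(|m-n|^{-1/2})$. On the levels $|m-n|\le n^{1/3}$ use
the Hilbert--Schmidt norm and the bound just proved. On the other levels use
$\Delta=\cO(n^{-1/6})$. This gives, for $\gamma=\pm e_j$,
\[
\|\Delta D_\gamma\Delta\|+\|\Delta D_\gamma P_n\|=\cO(n^{-1/6})\,.
\]
For large $n$, a Neumann series shows that $Q_n(H^h-z)Q_n$ is invertible on the
range of $Q_n$. The Schur complement
\[
a(z)=E_n-z+P_nVP_n-P_nVQ_n\big(Q_n(H^h-z)Q_n\big)^{-1}Q_nVP_n
\]
is a monotone family with $d=1$, and it is invertible exactly when $H^h-z$ is. For
every fixed $r$ we have, in $\cA_r$,
\[
a(z)=E_n-z+\frac12\sum_{j=1}^2v_j\Lambda_n^0(\xi_j)\,(U_{e_j}+U_{-e_j})+\cO(n^{-1/3})\,.
\]
So the part of the spectrum in $[2nhb,(2n+2)hb]$ is nonempty and lies within
$Cn^{-1/4}$ of $E_n$.

Fix $\delta>0$, and consider the $n$ for which the cosine in \eqref{e:fejer} has
modulus at least $\delta$ at both $\xi_1$ and $\xi_2$. Choose $R_1=R_2$ large,
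depending on $\delta$, and $r>R_1$. For all large such $n$, inequality
\eqref{e:dom} holds whenever $|E-E_n|\le Cn^{-1/4}$, and Theorem~\ref{t:crit}
applies. The sequence $c\sqrt n$ is equidistributed modulo $1$ for every $c>0$. So
the remaining $n$ have upper density $\cO(\delta)$. Since $\delta$ is arbitrary,
Theorem~\ref{t:high} is proved.

\appendix
\section{A fact on determinants}

\begin{prop}\label{p:app}
Let $a\in\cA_r$, and suppose that $a^y$ is invertible for some $|y|<r$. Then $N$ is
finite and convex on $\{|y|<r\}$, and $a^y$ is invertible for almost every $y$.
\end{prop}

\begin{proof}
Let $T=\pi_\theta(a^y)$. Let $1_n$ be the projection on the sites $-n\le j<n$, and
let $\varphi(j)=\max(n-|j|,0)$. For small real $s$ put
\[
M_n=e^{s\varphi}Te^{-s\varphi}1_n\,,\qquad u_n(\theta,y,s)=\frac1{4n}\log\det M_n^*M_n\,,
\]
where $M_n$ is defined on the range of $1_n$. By the Cauchy--Binet formula,
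$\det M_n^*M_n$ is a sum of squared moduli of minors. Hence $u_n$ is convex in $s$,
it is subharmonic in $\theta+iy_2/2\pi$, and $\int_\TT u_n\,d\theta$ is convex in
$y$. Jensen's inequality in an eigenbasis of $1_nT^*T1_n$ gives
\begin{equation}\label{e:low}
\int_\TT u_n(\theta,y,0)\,d\theta\ge N(y)\,.
\end{equation}

On the two halves of $[-n,n]$, the matrix $e^{s\varphi}Te^{-s\varphi}$ agrees with
$\pi_\theta(a^{y\pm se_1})$. Its entries decay exponentially. So by unique
ergodicity, for any polynomial $F$,
\[
\frac1n\Tr F(M_n^*M_n)\longrightarrow\tau F(|a^{y+se_1}|^2)+\tau F(|a^{y-se_1}|^2)
\]
uniformly in $\theta$. By approximation this extends to $F(t)=\log(t+\epsilon)$.
Put $\bar N(s)=\frac12(N(y+se_1)+N(y-se_1))$, and let $\sigma_n$ be the least
singular value of $M_n$. We have
$\det M_n^*M_n\le\sigma_n^2\epsilon^{-1}\det(M_n^*M_n+\epsilon)$. Letting
$n\to\infty$ and then $\epsilon\to0$, we get, uniformly in $\theta$,
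\begin{equation}\label{e:up}
u_n(\theta,y,\pm s)\le\bar N(s)+o(1)\,,\qquad
\frac{\log\sigma_n}{2n}\ge u_n(\theta,y,s)-\bar N(s)-o(1)\,.
\end{equation}
In particular $N$ is the pointwise limit of the convex functions
$\int_\TT u_n(\theta,y,0)\,d\theta$. It is convex and finite at an interior point,
so it is finite everywhere.

Fix $y_1$. By \eqref{e:low} and \eqref{e:up}, the subharmonic functions
$u_n(\cdot,\cdot,0)$ of $(\theta,y_2)$ converge to $N$ in $L^1_{\rm loc}$. By the
Riesz decomposition, their gradients then converge in $L^1_{\rm loc}$ as well (see
\cite[Section 3.2]{Ho}). So along a subsequence, for almost every $y_2$,
$u_n(\theta,y,0)\to N(y)$ uniformly in $\theta$. Take such a $y$ at which
$\partial N/\partial y_1$ exists, and choose $s>0$ so small that
$\bar N(s)-N(y)\le s/10$. Convexity in $s$ gives
$u_n(s)\ge2u_n(0)-u_n(-s)$. Hence, by \eqref{e:up},
\[
\frac{\log\sigma_n}{2n}\ge2\big(N(y)-\bar N(s)\big)-o(1)\,.
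\]
So $\sigma_n\ge e^{-ns/2}$ for all $\theta$ and for arbitrarily large $n$.

Let $v\in\ell^2$, and apply this bound to the vector $e^{s\varphi}1_nv$. We have
\[
e^{s\varphi}T1_nv=e^{s\varphi}1_nTv+e^{s\varphi}[T,1_n]v\,.
\]
At every nonzero entry $(j,j')$ of the commutator, $\varphi(j)\le|j-j'|$. Therefore
\[
e^{ns/2}|v(0)|\le e^{ns}\|1_nTv\|+C\sum_je^{-c\,|\,|j|-n|}\,|v(j)|\,,
\]
with $C$ and $c$ independent of $n$ and $\theta$. Apply this to all translates of
$v$ and take $\ell^2$ norms. We get $e^{ns/2}\|v\|\le C_n\|Tv\|+C'\|v\|$, with $C'$
independent of $n$. So $T$ is bounded below, and $a^y$ is invertible. The set of
$y$ where $a^y$ is not invertible is closed, and Fubini's theorem shows that it has
measure zero.
\end{proof}

\end{document}
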